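# Grafting on the Teichmüller space of an arbitrary hyperbolic surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a hyperbolic Riemann surface of any topological type, the disc included. We prove that grafting along a bounded measured lamination is a real analytic diffeomorphism of the Teichmüller space of $X$. We also prove that each point of this space is obtained from $X$ by grafting along exactly one bounded measured lamination. For closed surfaces these are theorems of Tanigawa, Scannell–Wolf and Dumas–Wolf. The proof rests on two estimates for closed surfaces which do not depend on the genus.

## 1. Introduction

To graft a hyperbolic surface $X$ along a weighted simple closed geodesic, one cuts $X$ open along the geodesic and inserts a flat cylinder whose height is the weight. Thurston extended this operation to all measured laminations $\mu$. The result is a projective surface $Gr_\mu(X)$, whose underlying Riemann surface is denoted by $gr_\mu(X)$.

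On a closed surface, any two of $X$, $\mu$ and $gr_\mu(X)$ determine the third. Tanigawa [Ta] proved that $gr_\mu$ is a real analytic homeomorphism of Teichmüller space when $\mu$ is a multicurve with weights in $2\pi\mathbb Z$. McMullen [Mc] treated one-dimensional Teichmüller spaces. Scannell and Wolf [SW] treated all measured laminations on closed and finitely punctured surfaces. Dumas and Wolf [DW] then showed that $\mu\mapsto gr_\mu(X)$ is a homeomorphism for each closed $X$.

In this paper we remove the hypothesis on the surface. For *every* Fuchsian group $\Gamma$ and every bounded invariant measured lamination $\mu$, we show that $gr_\mu$ is a real analytic diffeomorphism of $T(\Gamma)$. We also show that $\mu\mapsto gr_\mu(\mathbb H/\Gamma)$ is a homeomorphism from the space of such laminations onto $T(\Gamma)$ (Theorem 3.2). For the trivial group, the second statement answers a question of Schlenker [Sch, Question 5.7]. It fails for unbounded laminations. As a corollary, Tanigawa's construction of projective structures with Fuchsian holonomy extends to arbitrary hyperbolic Riemann surfaces.

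The proofs for closed surfaces combine Tanigawa's properness theorem with infinitesimal injectivity, which comes from integration over the surface. In general neither is available: $T(\Gamma)$ is not locally compact, and its tangent vectors are bounded but not square integrable. We take the theorems for closed surfaces as known, and prove two estimates that survive a passage to the limit. Theorem 3.4 is a pointwise substitute for properness. Its role is that of the a priori bound in the solution of the Schoen conjecture [Ma], [BeH]. Theorem 3.5 is an infinitesimal estimate with an integrable weight on the universal cover.

Three ideas come from earlier work. The vector fields used in Theorem 3.5 localize the positivity arguments of Faltings [F] and of Scannell–Wolf. The passage from variations of $X$ to variations of $\mu$, by Bonahon's complex linearity, is that of Dumas–Wolf. Analyticity is proved with the quasi-Fuchsian extension of grafting of Choi, Dumas and Rafi [CDR].

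Section 2 constructs the grafting map for bounded laminations. The results are stated and proved in section 3.

## 2. Bounded laminations, grafting and the Thurston metric

The letters $c,C$ denote positive constants, which may change from line to line.

### 2.1. Teichmüller spaces and bounded laminations

Let $\mathbb H$ be the unit disc with its hyperbolic distance $d$. A homeomorphism of the circle is *$K$-quasisymmetric* if it has a $K$-quasiconformal extension, and *normalized* if it fixes $1,i,-1$. The normalized quasisymmetric maps form the universal Teichmüller space $T$. The Möbius group of $\mathbb H$ acts on $T$ by precomposition followed by normalization. The Teichmüller space $T(\Gamma)$ of a Fuchsian group $\Gamma$ is the fixed set of $\Gamma$, a complex Banach submanifold of $T$.

We use the Douady–Earle extension [DE]. It is conformally natural, and it is quasiconformal and bi-Lipschitz with constants depending only on $K$. Its Beltrami coefficient converges locally uniformly when the boundary homeomorphisms converge uniformly.

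A measured lamination on $\mathbb H$ is a Radon measure on the space of geodesics whose support consists of disjoint geodesics. It is *bounded* if
$$\|\mu\|=\sup_{x\in\mathbb H}\mu\{\gamma: d(x,\gamma)\le1\}<\infty .$$
Let $\mathcal{ML}_b(\Gamma)$ be the set of bounded $\Gamma$-invariant laminations. It carries the uniform weak\* topology of [MS]: $\mu_n\to\mu$ if, for every continuous $f$ with compact support, $\int f\,d(A^*\mu_n-A^*\mu)\to0$ uniformly over Möbius maps $A$ of $\mathbb H$. If $h$ is $K$-quasisymmetric, then $\|h_*\mu\|\le C(K)\|\mu\|$. Laminations on a quotient surface are identified with their lifts.

We also need a weaker convergence. We say that $h_n\to h$ *boundedly* if the $h_n$ are uniformly quasisymmetric and converge uniformly. We say that $\mu_n\to\mu$ *boundedly* if $\sup\|\mu_n\|<\infty$ and $\mu_n\to\mu$ weak\*. Bounded sequences of either kind have boundedly convergent subsequences.

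Thurston's earthquake theorem gives a Möbius equivariant bijection between $T$ and the bounded laminations, under which the two kinds of bounded convergence correspond ([Th], [GHL], [Hu], [Ša]).

### 2.2. Approximation by closed surfaces

Fix torsion-free cocompact Fuchsian groups $\Gamma_n$ whose injectivity radii at $0$ tend to infinity. They exist because surface groups are residually finite.

**Lemma 2.1.** *Every $K$-quasisymmetric $h\in T$ is a bounded limit of maps $h_n\in T(\Gamma_n)$ with equivariant $K$-quasiconformal extensions. Every bounded lamination $\mu$ is a bounded limit of weighted multicurves $\mu_n$ on $\mathbb H/\Gamma_n$, with $\|\mu_n\|\le C(\|\mu\|)$.*

*Proof.* Restrict a Beltrami coefficient of $h$ to the Dirichlet domain of $\Gamma_n$ centered at $0$, and extend it by invariance. These coefficients converge pointwise, so their normalized solutions give the $h_n$.

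Apply this to the earthquake along $\mu$. The earthquake measures of the approximating maps are $\Gamma_n$-invariant and converge boundedly to $\mu$. Finally, on a closed surface, weighted multicurves are dense and $\|\cdot\|$ is upper semicontinuous. ∎

### 2.3. The grafted plane

Suppose first that $\mu$ is *discrete*, that is, a locally finite sum of weighted geodesics. The closures of its complementary regions are called *plaques*. The surface $Gr(\mu)$ is obtained by inserting a *strip* $\{z=x+iy:0\le y\le\theta\}$ along each leaf of weight $\theta$. Here $x$ is arclength along the leaf and $e^z$ is a projective coordinate. Let $\kappa:Gr(\mu)\to\mathbb H$ collapse the strips, and let $a$ be the indicator function of their union.

The Thurston metric $g$ is hyperbolic on plaques and equals $|dz|^2$ on strips. The coordinate $z$ extends to small $y<0$, where $g=|dz|^2/\cos^2y$. Thus $g$ is a complete $C^{1,1}$ metric of curvature $a-1$, and it is CAT(0).

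The horizontal lines of the strips are $g$-geodesics, on which $\kappa$ is isometric. Let $m(z,z')$ be the $y$-measure of the set of horizontal lines separating $z$ from $z'$. With $d=d(\kappa z,\kappa z')$ and $m=m(z,z')$,
$$\max(d,m)\le d_g(z,z')\le d+m\le C(1+\|\mu\|)(d+1).\tag{2.1}$$

Every point is the center of a projectively embedded round disc, its *maximal disc*, whose Poincaré metric agrees with $g$ at that point [KP]. When $Gr(\mu)$ is conformally a disc, with Poincaré metric $\rho$, we write
$$\rho=\sigma g,\qquad 0<\sigma\le1,\qquad \Lambda=\sup\sigma^{-1/2}.$$

For an arbitrary measured lamination, Thurston's construction gives a simply connected projective surface $Gr(\mu)$ and a proper surjection $\kappa:Gr(\mu)\to\mathbb H$. The construction is natural under isometries and has the following standard properties (see [KT], [KP], [BB]).

* **(G1)** The projective structure determines $(\kappa,\mu)$ up to an isometry of $\mathbb H$.
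* **(G2)** If $\mu_n\to\mu$ boundedly, there are projective embeddings $j_n$ into $Gr(\mu_n)$ of open sets exhausting $Gr(\mu)$, such that $\kappa_n\circ j_n\to\kappa$ locally uniformly.

Property (G2) is the local form of the continuity of grafting. To see it, choose a point of $\mathbb H$ on no atom of $\mu$ or of any $\mu_n$. Parametrize the preimage of each ray from this point by length plus transverse measure. In these polar coordinates the collapsing maps converge locally uniformly. So do the developing maps $D_n$, by the continuity of the bending cocycle [EM, §3.11]. Then $j_n$ is the branch of $D_n^{-1}\circ D$ close to the identity.

**Proposition 2.2.** *Let $\mu$ be discrete and bounded. Then $Gr(\mu)$ is conformally a disc, and each of $\Lambda$ and $\|\mu\|$ is bounded in terms of the other.*

*Proof.* Let constants depend on an upper bound for $\|\mu\|$. The preimage under $\kappa$ of a unit ball has $g$-area at most $C$. Fix a point $z_0$, and put $r(z)=d(\kappa z_0,\kappa z)$.

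On the annulus $\{r>1\}$, the length element $ds_g/\sinh r$ has area at most $C$ and gives every essential loop length at least $2\pi$. So this annulus has modulus at most $C$. Hence $Gr(\mu)$ is the unit disc, and if we take $z_0=0$, the set $\{r\le1\}$ has Euclidean diameter at least $c$.

The annulus $\{1<r<2\}$ has $g$-width at least $1$ and bounded area, so its modulus is at least $c$. By Teichmüller's modulus theorem, $\{r<2\}$ contains a Euclidean disc of definite radius about $0$. The area density of $g$ is subharmonic and has bounded integral over this disc. It is therefore bounded at $0$, which proves $\Lambda\le C$.

For the converse, enclose a unit ball in a geodesic polygon and subdivide the sides. This shows the following, with $c$ absolute.

> $(*)$ For $0<\ell\le1$ and $0<s\le c\ell\|\mu\|$, there are two horizontal lines at $m$-distance $s$ whose images in $\mathbb H$ are at distance at most $\ell$.

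Suppose that this applies with $s$ large and $\ell=e^{-3s}$. The two images do not cross, so they stay within distance $1$ of each other along a length $4s$. We obtain a $g$-geodesic quadrilateral with a side of length $4s$ on the first line, the opposite side on the second, and two sides of length at most $s+1$. The midpoint of the first side is at distance at least $s-1$ from the other three sides. But $g$ is $\Lambda$-bi-Lipschitz to $\rho$, so its quadrilaterals are $C(\Lambda)$-thin. This bounds $s$, and hence $\|\mu\|$. ∎

### 2.4. The grafting map

**Proposition 2.3.** *Let $\|\mu\|\le M$. Then $Gr(\mu)$ is conformally a disc and $\kappa$ is a quasi-isometry for $\rho$, with constants depending only on $M$.*

*Uniformize $Gr(\mu)$ so that the boundary map of $\kappa$ is normalized. Let $q_\mu\in T$ be the inverse of this boundary map, and let $S_\mu$ be the Schwarzian derivative of the developing map. The hyperbolic sup norm of $S_\mu$ is at most $C(M)$. If $\mu_n\to\mu$ boundedly, then $q_{\mu_n}\to q_\mu$ boundedly and $S_{\mu_n}\to S_\mu$ locally uniformly.*

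*Proof.* Let $\mu_n\to\mu$ boundedly, and assume that the first assertion holds uniformly for the $\mu_n$. Identify $Gr(\mu_n)$ with the disc so that $j_n$ sends a fixed base point to $0$. A subsequence of the $j_n$ converges to a holomorphic map $j$ into the disc. Moreover $d_\rho(jz,jz')$ is comparable with $d(\kappa z,\kappa z')$, with the same additive and multiplicative constants. So $j$ is proper. It is injective by Hurwitz's theorem, and hence an isomorphism.

It follows that $\kappa_n\to\kappa\circ j^{-1}$ locally uniformly, and that the Schwarzians converge. Since the $\kappa_n$ are uniform quasi-isometries, their boundary maps converge as well.

Our assumption holds for discrete $\mu_n$, by (2.1) and Proposition 2.2. By Lemma 2.1, the first assertion therefore holds for all $\mu$, and the argument then applies to every boundedly convergent sequence. The bound for $S_\mu$ follows from compactness and Möbius invariance. ∎

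For $h\in T$ and a bounded lamination $\mu$, put
$$Gr_\mu(h)=Gr(h_*\mu),\qquad gr_\mu(h)=q_{h_*\mu}\circ h .$$
The point $gr_\mu(h)$ and the Schwarzian of $Gr_\mu(h)$ are continuous under bounded convergence of $(h,\mu)$. The construction is Möbius equivariant, so $gr_\mu$ preserves $T(\Gamma)$ when $\mu\in\mathcal{ML}_b(\Gamma)$. For closed surfaces it is the usual grafting map.

## 3. Grafted structures on arbitrary hyperbolic surfaces

We first record what we use about a closed surface $\Sigma$. Let $P(\Sigma)$ be its space of marked projective structures. Give it the complex structure for which the holonomy map is a local biholomorphism.

**Theorem 3.1.** *Let $\Sigma$ be closed, of genus at least two.*

(a) (Scannell–Wolf [SW]; see also [DW, Theorem 1.2].) *Each $gr_\mu$ is a real analytic diffeomorphism of $T(\Sigma)$.*

(b) (Dumas–Wolf [DW, Theorem 1.1].) *For each $X$, the map $\mu\mapsto gr_\mu(X)$ is a homeomorphism from $\mathcal{ML}(\Sigma)$ onto $T(\Sigma)$.*

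(c) (Bonahon [Bo]; see [DW, Theorem 2.3, Corollary 2.5, Theorem 3.4].) *The set $P^X=\{Gr_\mu(X):\mu\in\mathcal{ML}(\Sigma)\}$ is a $C^1$ submanifold of $P(\Sigma)$. Each of its tangent vectors at $Gr_\mu(X)$ has the form $i\,dGr_\mu(\dot X)$ with $\dot X\in T_XT(\Sigma)$.*

Our main result is the following.

**Theorem 3.2.** *Let $\Gamma$ be any Fuchsian group.*

(i) *For every $\mu\in\mathcal{ML}_b(\Gamma)$, the map $gr_\mu:T(\Gamma)\to T(\Gamma)$ is a real analytic diffeomorphism.*

(ii) *The map $\mu\mapsto gr_\mu(\mathbb H/\Gamma)=q_\mu$ is a homeomorphism from $\mathcal{ML}_b(\Gamma)$ onto $T(\Gamma)$.*

We draw a consequence for projective structures before giving the proof.

**Corollary 3.3.** *Let $Y$ be any hyperbolic Riemann surface. For each bounded measured lamination $\mu$ on $Y$ there is exactly one $X\in T(Y)$ such that $Gr_\mu(X)$ is a projective structure on the marked surface $Y$. These structures are distinct and have bounded Schwarzian. If $Y$ contains a simple closed geodesic, infinitely many of them have Fuchsian holonomy.*

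*Proof of Corollary 3.3.* The first assertion is Theorem 3.2(i). The second follows from (G1) and Proposition 2.3. A weighted simple closed geodesic is bounded, by the collar lemma. If its weight lies in $2\pi\mathbb Z$, the bending cocycle is trivial, so the holonomy is the Fuchsian representation of $X$. ∎

*Remark.* Boundedness cannot be omitted from (ii). Let $\mu$ be the unbounded lamination of the upper half-plane by vertical lines, with transverse measure $dx$. Its Thurston metric is $(1+1/y)^2dx^2+dy^2/y^2$. This metric is uniformized by $x+i\log(1+y)$, so $q_\mu=\mathrm{id}=q_0$.

*Proof of Theorem 3.2.* Both maps are $\Gamma$-equivariant, and an equivariant bijection matches the fixed sets of $\Gamma$. We may therefore assume that $\Gamma$ is trivial. We show that

1. both maps are surjective;
2. both maps are injective;
3. $gr_\mu$ is real analytic;
4. $gr_\mu^{-1}$ is real analytic, and the map in (ii) is a homeomorphism.

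### Proof of (1)

We need the following bound, which does not involve the genus.

**Theorem 3.4.** *Let $\mu$ be a measured lamination on a closed hyperbolic surface. Suppose that either*

(a) $\|(q_\mu)_*\mu\|\le K$, *or*

(b) *$q_\mu$ is $K$-quasisymmetric.*

*Then $\|\mu\|\le C(K)$.*

*Proof of Theorem 3.4.* By density and the continuity of grafting on the closed surface, we may assume that $\mu$ is a multicurve. By Proposition 2.2 it suffices to bound $\Lambda$. We assume that $\Lambda$ is large, and write $Y=Gr(\mu)$.

We use a quantitative Morse lemma. Let $\gamma$ be a proper bi-infinite path in $\mathbb H$, and let $A\ge2$. Suppose that each subarc has length at most $A(d+1)$, where $d$ is the distance between its ends. Let $\bar\gamma$ be the geodesic with the same endpoints as $\gamma$.

> **(M)** Every point of $\bar\gamma$ is within $C\log A$ of $\gamma$. Every point of $\gamma$ lies on a subarc whose two ends are within $C\log A$ of a single point of $\bar\gamma$.

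Indeed, let $s=\sup_{x\in\bar\gamma}d(x,\gamma)$. The usual proof [BrH, III.H.1.7] gives a path of length at most $CA(s+1)$ which goes around a ball of radius $s-1$ centered on $\bar\gamma$. Thus $e^s\le CA(s+1)$, which is the first statement. For the second, split $\gamma$ into two rays at the given point. Their closed $s$-neighborhoods cover the connected set $\bar\gamma$, so they intersect on $\bar\gamma$.

*Step 1. Each complete $g$-geodesic $\gamma$ is within $\rho$-Hausdorff distance $R=C\log\Lambda$ of the $\rho$-geodesic $\bar\gamma$ with the same endpoints.*

By (M) with $A=\Lambda$, the geodesic $\bar\gamma$ lies within $R$ of $\gamma$, and $\gamma$ lies within some finite distance of $\bar\gamma$. Let $H$ be a side of $\gamma$, and let $\bar H$ be the corresponding side of $\bar\gamma$.

The function $s=d_g(\cdot,Y\setminus H)$ is $g$-convex, hence subharmonic. On $\bar\gamma$ it is at most $\Lambda R$. On the half-plane $Y\setminus\bar H$ it vanishes beyond a finite distance from $\bar\gamma$, and so it is bounded there. Comparison with the harmonic measure of $\bar\gamma$ gives
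$$s(z)\le C\Lambda R\,e^{-d_\rho(z,\bar H)}\qquad(z\notin\bar H).$$
Thus every point with $s\ge1$ is within $C\log\Lambda$ of $\bar H$. Each point of $\gamma$ is at $g$-distance $1$ from such a point, for either choice of $H$. It is therefore within $C\log\Lambda$ of both sides of $\bar\gamma$, and hence of $\bar\gamma$.

*Step 2. Let $B$ be the $\rho$-ball of radius $2$ about a point $z_0$ where $\sigma=\Lambda^{-2}$. Then*
$$\operatorname{diam}\kappa(B)\ge c\Lambda\qquad\text{and}\qquad\sup_{z\in B}m(z_0,z)\ge c\Lambda.\tag{3.1}$$

Let $\chi\ge0$ be a fixed smooth cutoff function, supported in $B$ and equal to $1$ on the concentric unit ball. The area density of $g$ is subharmonic, so $\int\chi\,dA_g\ge c\Lambda^2$. The curvature equation gives
$$\int\chi(1-a)\,dA_g=\int\Big(\chi-\tfrac12(\log\sigma)\Delta_\rho\chi\Big)dA_\rho\le C\log\Lambda .$$
Consequently
$$\int\chi a\,dA_g\ge c\Lambda^2,\qquad\text{while}\qquad\int|\nabla\chi|_g\,dA_g\le C\Lambda.\tag{3.2}$$

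On each horizontal line, $\int\chi\,dx\le\operatorname{diam}\kappa(B)\int|\chi_x|\,dx$. Integrating in $y$ and using (3.2), we get the first inequality in (3.1).

For the second, put $t=m(z_0,\cdot)$ and define a vector field $n$ with $|n|\le1$ as follows. On strips, $n=\nabla t$. On a plaque containing $z_0$, $n=0$. On any other plaque, $n$ is the gradient of the distance from the side facing $z_0$. The divergence of $n$ is nonnegative on each piece, and its normal component can only jump upward as we move away from $z_0$. So $\operatorname{div}n\ge0$ as a distribution. Testing against $\chi t$ gives
$$\int\chi a\,dA_g\le\int t\,|\nabla\chi|_g\,dA_g,$$
and (3.2) applies again.

*Step 3. Case (a).*

The horizontal lines separating two points of $B$ all meet $B$. By Step 1, the corresponding leaves of $(q_\mu)_*\mu$ meet the $\rho$-ball of radius $R+2$ about $z_0$. These leaves are nested, so they all meet one segment of length at most $2R+4$. Now (3.1) gives $\Lambda\le CK\log\Lambda$, which bounds $\Lambda$.

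*Step 4. Case (b).*

Let constants depend on $K$. The maps $q_\mu^{\pm1}$ send two geodesics at distance $d$ to two geodesics at distance at most $C(d+1)$. By $(*)$ with $\ell=1$ and Step 1, there are two horizontal lines at $m$-distance $c\|\mu\|$ and at $\rho$-distance at most $C+2R$. Therefore
$$\|\mu\|\le C\Lambda\log\Lambda.\tag{3.3}$$

We claim that the $\kappa$-image of a complete $g$-geodesic $\gamma$ stays within $R'=C\log\Lambda$ of the geodesic of $\mathbb H$ with the same endpoints. For $o\in\mathbb H$, choose $\tilde o\in\kappa^{-1}(o)$ and put
$$E_o(z)=\cosh d(o,\kappa z)+\int\sinh d(o,\kappa l)\,dm(l),$$
where the integral is over the horizontal lines $l$ separating $z$ from $\tilde o$. (This is an affine coordinate function in the Minkowski model of $g$ described in [BB].)

The function $E_o$ is convex on each plaque and each strip. It is $C^1$, because along a geodesic at distance $s$ from $o$, the normal derivative of $\cosh d(o,\cdot)$ is constantly $\sinh s$. Hence $E_o$ is $g$-convex. The leaves in the integral cross the segment $[o,\kappa z]$, so
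$$\cosh d(o,\kappa z)\le E_o(z)\le C(1+\|\mu\|)\cosh d(o,\kappa z).$$

By (2.1), we may apply (M) to $\kappa\circ\gamma$ with $A=C(1+\|\mu\|)$. By (3.3), each point of $\gamma$ then lies on a segment whose ends are mapped within $C\log\Lambda$ of one point $o$ of the straightened geodesic. Convexity of $E_o$ bounds it on the whole segment, and the claim follows.

Now take $z,z'\in B$ with $L=d(\kappa z,\kappa z')\ge c\Lambda$. We may assume that $L>2R'+2$, since otherwise $\Lambda$ is bounded. Draw the perpendiculars to $[\kappa z,\kappa z']$ at distance $R'+1$ from its two ends. By the claim, each of the two $g$-geodesics with the corresponding endpoints separates $z$ from $z'$, and so meets $B$. By Step 1, their $\rho$-straightenings are at distance at most $2R+4$. Hence
$$L-2R'-2\le C(2R+5).$$
Again $\Lambda\le C\log\Lambda$. ∎

We can now prove (1). Let $k\in T$, and approximate it by $k_n\in T(\Gamma_n)$ as in Lemma 2.1.

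For (i), approximate $\mu$ by multicurves $\mu_n$. Theorem 3.1(a) gives $h_n\in T(\Gamma_n)$ with $gr_{\mu_n}(h_n)=k_n$. Put $\lambda_n=(h_n)_*\mu_n$. The laminations $(q_{\lambda_n})_*\lambda_n=(k_n)_*\mu_n$ are uniformly bounded, and so are the $\lambda_n$ by Theorem 3.4(a). Hence the maps $h_n=q_{\lambda_n}^{-1}\circ k_n$ are uniformly quasisymmetric. Any subsequential limit $h$ satisfies $gr_\mu(h)=k$.

For (ii), Theorem 3.1(b) gives laminations $\mu_n$ with $q_{\mu_n}=k_n$. They are uniformly bounded by Theorem 3.4(b), and any subsequential limit satisfies $q_\mu=k$. Note that $\|\mu\|$ is bounded in terms of the quasisymmetry constant of $k$. ∎

### Proof of (2)

We first describe a tangent vector $\dot Z$ to $P(\Sigma)$, where $\Sigma$ is closed. Let $Z_t$ be a path with this velocity. Uniformize the universal covers by the disc, with coordinate $w$ and normalized boundary markings. Let $D_t$ be the developing maps and $S_t$ their Schwarzians.

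Let $\nu$ be the harmonic Beltrami differential representing the variation of the complex structure. Choose normalized equivariant diffeomorphisms $W_t$ of the disc with Beltrami coefficient $t\nu+o(t)$. Their velocity $G$ is the solution of $G_{\bar w}=\nu$ which is tangent to the circle and vanishes at $1,i,-1$.

The velocity of $D_t\circ W_t$, pulled back by $D=D_0$, is the vector field $F=\dot D/D'+G$. Define a quadratic differential $\phi$ by $\phi=F_{zzz}\,dz^2$ in projective coordinates $z$. In the coordinate $w$,
$$\phi=\dot S+G_{www}+2SG_w+S_wG.\tag{3.4}$$

A deck transformation changes $F$ by a Möbius vector field, given by the derivative of the holonomy. So $\phi$ is invariant. The pair $(\nu,\phi)$ determines $\dot Z$ and depends continuously on it. It also depends complex linearly on $\dot Z$, because $F$ is determined by the holonomy cocycle and the condition that $F_{\bar w}$ be harmonic.

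**Theorem 3.5.** *For every $M$ there are $\varepsilon>0$ and $C$ with the following property. Let $\mu$ be a measured lamination with $\|\mu\|\le M$ on a closed hyperbolic surface $X$, and let $\dot Z$ be a tangent vector at $Gr_\mu(X)$. Suppose that either*

(a) *$\mu$ is a multicurve and $\dot Z=dGr_\mu(\dot X)$, or*

(b) *$\dot Z$ is tangent to $P^X$.*

*Then, in any disc coordinate $w$ on the universal cover,*
$$|\phi(0)|^2\le C\int(1-|w|^2)^{1+\varepsilon}|\nu|^2\,dA_\rho.\tag{3.5}$$
*In case (a), the Teichmüller norm of $\dot X$ is at most $C\|\nu\|_\infty$.*

Since $\varepsilon>0$, the weight is integrable with respect to hyperbolic area. This is what makes the estimate useful.

*Proof of Theorem 3.5.* For multicurves, (b) follows from (a) by Theorem 3.1(c) and complex linearity. It then follows for all $\mu$, because multicurves are dense and $P^X$ is $C^1$. So assume (a), and let constants depend only on $M$. In particular $\Lambda\le C$.

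Unless otherwise indicated, norms, derivatives and integrals refer to $g$. We write tensors in unit frames, identify vectors with complex numbers, and put
$$\partial=\tfrac12(\nabla_1-i\nabla_2),\qquad \bar\partial=\tfrac12(\nabla_1+i\nabla_2).$$
Thus $\nabla u=2\bar\partial u$ for a real function $u$, and $\operatorname{div}\xi=2\operatorname{Re}\partial\xi$. On strips we use the frame $\partial_x,\partial_y$.

*Step 1. The linearized equations.*

On a plaque $P$ we have $D_t=B_P(t)\circ\kappa_t$, and on a strip $A$ we have $D_t=B_A(t)\circ e^z$, with Möbius maps $B_P(t)$ and $B_A(t)$. Suppose that $A$ has width $\theta$ and lies between $P$ and $P'$. Then
$$B_A=B_P\circ J,\qquad B_A(e^{i\theta}\,\cdot\,)=B_{P'}\circ J,\tag{3.6}$$
where $J=J(t)$ is a Möbius map from the right half-plane onto $\mathbb H$ taking the positive real axis to the leaf.

On each piece, let $\xi$ be the velocity of $B(t)^{-1}\circ D_t\circ W_t$, regarded as a vector field. It differs from $F$ by a Möbius vector field. So $\bar\partial\xi=\nu$, and $\phi$ equals $\partial^3\xi$ on plaques and $\partial^3\xi-\partial\xi$ on strips.

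Since $\theta$ does not depend on $t$, differentiating (3.6) gives
$$\xi_P=\xi_A+k_A,\qquad\xi_{P'}=\xi_A+k_A\tag{3.7}$$
near the two edges of $A$. Here $k_A=\dot JJ^{-1}$ is a Killing field of $\mathbb H$, read in the chart of the adjacent plaque.

Put $f=\partial\xi=u+iv$ and $f'=\partial f$. On strips put $V=\operatorname{Im}\xi$. Define a vector field $p$ by
$$p=\overline{f'}+\tfrac12\xi\quad\text{on plaques},\qquad p=\overline{f'}+iV\quad\text{on strips}.$$
On a plaque the curvature identity reads $\bar\partial f=\partial\nu+\frac12\xi$, so $\nabla u=p+\partial\nu$. In particular, adding a Killing field to $\xi$ changes neither $u$ nor $p$.

For the metric $|dz|^2/\cos^2y$ we have $\partial\xi=\xi_z-i\xi\tan y$. Along $y=0$ this gives $\partial\xi=\xi_z$ and $\partial^2\xi=\xi_{zz}-\frac12\xi$. Together with (3.7), it shows that $u$ and $p$ are continuous across the edges of the strips.

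A deck transformation changes $\xi$ by a Killing field on a plaque and by a real constant on a strip. Hence the functions $Q_0,Q\ge0$ defined by
$$Q_0^2=|\phi|^2+a|f|^2+a|f'|^2,\qquad Q^2=Q_0^2+u^2+|p|^2$$
descend to the closed surface and are bounded. On strips, $|V|\le|p|+|f'|$.

Let $\tau(z)$ be the $L^2(dA_\rho)$ norm of $\nu$ on the unit $\rho$-ball about $z$. The inclusion of the maximal disc at $z$ has hyperbolic derivative at least $1/\Lambda$ at its center. Since $\nu$ is harmonic, Cauchy's estimates bound its derivatives of order at most three, on each piece, by $C\tau$.

Write $\equiv$ for equality up to an error of size $C\tau$. Differentiating the definitions, we find $\bar\partial\phi\equiv0$ everywhere. On plaques we find
$$\nabla u\equiv p,\qquad\partial p\equiv u,\qquad\bar\partial p\equiv\bar\phi,\tag{3.8}$$
and on strips
$$\begin{gathered}\nabla u\equiv\overline{f'},\qquad\partial p\equiv\tfrac12f,\qquad\bar\partial p\equiv\bar\phi+\tfrac12\bar f,\\ V_x\equiv v,\qquad f_x\equiv f',\qquad f'_x\equiv\phi+f.\end{gathered}\tag{3.9}$$

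*Step 2. Two vector fields.*

Define
$$N=\tfrac12(|p|^2-u^2),\qquad\Phi=\overline{\phi p}+a\operatorname{Re}(\bar ff')\,\partial_x,\qquad\Psi=up+aVv\,\partial_x .$$
The function $N$ is continuous. The normal components of $\Phi$ and $\Psi$ are continuous across the edges of the strips. So the edges contribute nothing when we integrate by parts.

In quadratic expressions, let $\equiv$ allow an error of size $C\tau(Q+\tau)$. On plaques, (3.8) gives
$$\Phi\equiv\nabla N,\qquad\operatorname{div}\Phi\equiv2|\phi|^2,\qquad\operatorname{div}\Psi\equiv|p|^2+2u^2,\qquad|\Psi|=|u||p|.\tag{3.10}$$
On strips, (3.9) gives
$$\begin{aligned}
\nabla N&\equiv\overline{\phi p}+\bar f\operatorname{Re}p-u\overline{f'}=\overline{\phi p}+i\operatorname{Im}(\bar ff'),\\
\operatorname{div}\Phi&\equiv\big(2|\phi|^2+\operatorname{Re}(\phi\bar f)\big)+\big(|f'|^2+\operatorname{Re}(\phi\bar f)+|f|^2\big),\\
\operatorname{div}\Psi&\equiv\big(|f'|^2-V\operatorname{Im}f'+u^2\big)+\big(v^2+V\operatorname{Im}f'\big).
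\end{aligned}$$
Also $\Psi=i\bar f\operatorname{Im}p+\operatorname{Re}(\bar ff')$ there. Thus, on strips,
$$\begin{gathered}\Phi\equiv\nabla N+f\overline{f'},\qquad\operatorname{div}\Phi\equiv2|\phi+\tfrac12f|^2+\tfrac12|f|^2+|f'|^2,\\ \operatorname{div}\Psi\equiv|f|^2+|f'|^2,\qquad|\Psi|\le|f|(|p|+|f'|).\end{gathered}\tag{3.11}$$

*Step 3. The weighted inequality.*

Let $0<\varepsilon\le\frac12$. The constants in Steps 3 and 4 do not depend on $\varepsilon$. Put
$$r=|w|,\qquad \eta=(1-r^2)^{1+\varepsilon},\qquad \zeta=(1-r^2)\eta.$$
Since $\rho=\sigma g$, direct differentiation gives
$$\Delta\eta=-\sigma\zeta+O(\varepsilon\eta),\qquad|\nabla\eta|\le\sqrt\sigma\,r\eta+\varepsilon\eta,\qquad|\nabla\zeta|\le2\sqrt\sigma\,r\zeta+\varepsilon\eta .$$

All the fields are bounded and $\eta$ is integrable, so there are no boundary terms at infinity. We expand $\int\operatorname{div}(\eta\Phi+\frac12\zeta\Psi)=0$ and use $\int\langle\nabla\eta,\nabla N\rangle=-\int N\Delta\eta$. By (3.10) and (3.11),
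$$\int I\le C\varepsilon\int\eta Q^2+C\int\eta\tau(Q+\tau),\tag{3.12}$$
where on plaques
$$I=2\eta|\phi|^2+\zeta\Big[\tfrac\sigma2(|p|^2-u^2)+\tfrac12|p|^2+u^2-\sqrt\sigma\,r|u||p|\Big],$$
and on strips
$$\begin{aligned}I={}&\eta\Big[2|\phi+\tfrac12f|^2+\tfrac12|f|^2+|f'|^2-r|f||f'|\Big]\\&+\zeta\Big[\tfrac\sigma2(|p|^2-u^2)+\tfrac12|f|^2+\tfrac12|f'|^2-\sqrt\sigma\,r|f|(|p|+|f'|)\Big].\end{aligned}$$

We claim that $I\ge c\eta Q_0^2$. On plaques the bracket is nonnegative, because $\sqrt\sigma|u||p|\le\frac\sigma2|p|^2+\frac12u^2$ and $\sigma\le1$.

On strips we use $\sigma u^2\le|f|^2$ and
$$\tfrac\sigma2|p|^2-\sqrt\sigma\,r|f||p|\ge-\tfrac12r^2|f|^2.$$
With $s=r^2$, this gives
$$I/\eta\ge2|\phi+\tfrac12f|^2+\tfrac12(1-s+s^2)|f|^2+\tfrac12(3-s)|f'|^2-\sqrt s\,(2-s)|f||f'| .$$
The quadratic form in $|f|$ and $|f'|$ is uniformly positive definite for $0\le s\le1$, since
$$(1-s+s^2)(3-s)-s(2-s)^2=3-8s+8s^2-2s^3\ge3-8s+6s^2\ge\tfrac13 .$$
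This proves the claim.

*Step 4. Control of $p$ and $u$.*

For a compactly supported function $b$ on the disc and a smooth real function $\psi$, integration by parts with respect to Euclidean area gives
$$\int|b_{\bar w}|^2e^\psi=\int|b_w+\psi_wb|^2e^\psi+\int\psi_{w\bar w}|b|^2e^\psi .$$
Take $e^\psi=(1-r^2)^{\varepsilon-1}$, so that $\psi_{w\bar w}=(1-\varepsilon)(1-r^2)^{-2}$. Applying the identity to cutoffs of the $w$-component of $p$, we obtain
$$\int\eta|p|_\rho^2\,dA_\rho\le8\int\eta|\bar\partial p|^2\,dA_\rho .$$
Since $\Lambda\le C$, equations (3.8) and (3.9) now give $\int\eta|p|^2\le C\int\eta(Q_0^2+\tau^2)$.

Next, the identity $\int\operatorname{div}(\eta\Psi)=0$ gives
$$2\int\eta(1-a)u^2\le2\int\eta|\Psi|+C\int\eta\tau(Q+\tau).$$
On strips $|u|\le|f|$. With the bounds on $|\Psi|$ and the Cauchy–Schwarz inequality, we conclude that
$$\int\eta Q^2\le C\int\eta(Q_0^2+\tau^2).$$

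Combine this with (3.12) and the claim of Step 3. Fix $\varepsilon=\varepsilon(M)$ so small that the first term on the right of (3.12) is absorbed. The values of $\eta$ on a unit ball are comparable, so we obtain
$$\int\eta Q^2\le C\int\eta\tau^2\le C\int\eta|\nu|^2\,dA_\rho.\tag{3.13}$$
Since $\bar\partial\phi\equiv0$, the Cauchy–Pompeiu formula turns (3.13) into (3.5).

*Step 5. The bound for $\dot X$.*

The center of the weight is arbitrary. So by (3.13), the $L^2$ norm of $Q$ on every unit $\rho$-ball is at most $C\|\nu\|_\infty$.

A Killing field $k$ of $\mathbb H$ is determined by its value and its rotation $\operatorname{Im}\partial k$ at one point. These data also define its norm at that point. For $z$ in a plaque, let $\mathcal K(z)$ be the Killing field with value $\xi(z)$ and rotation $v(z)$ at $\kappa z$. For $z$ in a strip $A$, use the same definition in the frame along the leaf, and add $k_A$. By (3.7), $\mathcal K$ is continuous. It transforms under deck transformations by the cocycle of $\dot X$.

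A Killing field satisfies $\nabla_e\xi=ive$ and $i\nabla v=\xi$, and $d\mathcal K$ measures the failure of these equations. On plaques,
$$\nabla_e\xi-ive\equiv ue,\qquad i\nabla v-\xi\equiv-p.$$
On strips, the value and rotation of $\mathcal K_x$ are $\equiv(u,\operatorname{Im}f'-V)$, and those of $\mathcal K_y$ are $\equiv(if,\operatorname{Re}f')$. Hence $|d\mathcal K|\le C(Q+\tau)$ in the norm at $\kappa z$.

For $o\in\mathbb H$, let $\overline{\mathcal K}(o)$ be the average of $\mathcal K$ with respect to $\chi(d(o,\kappa z))\,dA_g$, where $\chi$ is a fixed smooth bump function which is constant near $0$. Since $\kappa$ is a uniform quasi-isometry, the Poincaré inequality gives $|d\overline{\mathcal K}|\le C\|\nu\|_\infty$. The vector field $o\mapsto\overline{\mathcal K}(o)(o)$ transforms by the cocycle of $\dot X$. Its $\bar\partial$-derivative is therefore a Beltrami differential representing $\dot X$, and it is bounded by $C|d\overline{\mathcal K}|$. ∎

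We can now prove (2). Suppose that
$$gr_{\mu^0}(h^0)=gr_{\mu^1}(h^1)=k,$$
where either (a) $\mu^0=\mu^1$, or (b) $h^0=h^1=\mathrm{id}$. Approximate $(h^j,\mu^j)$ by $(h_n^j,\mu_n^j)$ as in Lemma 2.1, preserving the assumed equality. Both sequences $k_n^j=gr_{\mu_n^j}(h_n^j)$ converge boundedly to $k$.

Let $\beta_n$ be the Beltrami coefficient of the Douady–Earle extension of $k_n^1\circ(k_n^0)^{-1}$. Then $\sup_n\|\beta_n\|_\infty<1$, and $\beta_n\to0$ locally uniformly. The coefficients $t\beta_n$, for $0\le t\le1$, define smooth paths $k_{n,t}$ in $T(\Gamma_n)$ from $k_n^0$ to $k_n^1$. The maps $k_{n,t}$ are uniformly quasisymmetric.

The normalized solutions of $t\beta_n$ tend to the identity. So the velocities of these paths are represented by uniformly bounded Beltrami differentials, which tend to $0$ locally uniformly, and uniformly in $t$. The harmonic projection has a Möbius invariant integrable kernel. Hence the harmonic representatives $\nu_{n,t}$ have the same properties.

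Lift $k_{n,t}$ to a path of projective structures $Z_{n,t}$, keeping the lamination fixed in case (a) and the hyperbolic surface fixed in case (b). By Theorem 3.1 the lift exists and is unique, so its ends are the structures $Gr_{\mu_n^j}(h_n^j)$. In case (a) it is smooth. In case (b) it is $C^1$, because (3.5) shows that the $C^1$ bijection $P^X\to T(\Gamma_n)$ has injective differential.

By Theorem 3.4, the grafting laminations of all the $Z_{n,t}$ have norm at most some fixed $M$. The Schwarzians $S_{n,t}$ are therefore uniformly bounded. By (3.5) and dominated convergence, $\phi_{n,t}\to0$ locally uniformly, and uniformly in $t$. The vector fields $G_{n,t}$ tend to $0$ in the same sense, together with their derivatives. Now (3.4) gives
$$S_{n,1}-S_{n,0}=\int_0^1\dot S_{n,t}\,dt\longrightarrow0 .$$

By Proposition 2.3, $Gr_{\mu^0}(h^0)$ and $Gr_{\mu^1}(h^1)$ are the same projective structure on the disc. By (G1), their collapsing maps differ by an isometry, which also matches their laminations. The boundary values $h^j\circ k^{-1}$ of the collapsing maps are normalized, so this isometry is the identity. Hence $h^0=h^1$ and $\mu^0=\mu^1$. ∎

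### Proof of (3)

Right translations of $T$ are biholomorphic, and $gr_\mu(h'\circ h)=gr_{h_*\mu}(h')\circ h$. So it suffices to work near the origin. We follow the idea of [CDR, Theorem C], keeping all constants absolute.

Let $\mathcal B$ be the complex Banach space of bounded Beltrami differentials on the sphere which are harmonic on $\mathbb H$ and on its exterior. Call $\beta\in\mathcal B$ *real* if it is symmetric in the circle. The boundary maps $h_\beta$ of the normalized solutions, for small real $\beta$, form a chart of $T$.

Let $\mu_n$ be as in Lemma 2.1. Define $\beta_n$ by restricting $\beta$ to the Dirichlet domain of $\Gamma_n$ and its mirror image, extending by invariance, and taking the harmonic projection. The map $\beta\mapsto\beta_n$ is complex linear, has norm at most $3$, and preserves reality. Moreover $\beta_n\to\beta$ pointwise.

For $\|\beta\|<1/6$, let $W$ be the normalized quasiconformal map of the sphere with coefficient $\beta_n$. For a leaf $\gamma$ of $\mu_n$, parametrized by arclength, put
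$$L(x)=\log J^{-1}W(\gamma(x)),$$
where $J$ is a Möbius map taking $0$ and $\infty$ to the ends of $W\circ\gamma$.

The derivative $L'(x)$ is holomorphic in $\beta$ and equals $1$ at $\beta=0$. It is also bounded by an absolute constant. Indeed, after Möbius changes of coordinates, $W$ fixes $\gamma(x)$ and the two ends of $\gamma$, placed at three standard points. Such maps form a compact family, and their coefficients have bounded derivatives near $\gamma(x)$, so interior regularity bounds $L'(x)$. By the Schwarz lemma, there is an absolute $\delta\in(0,1/6)$ such that $|L'-1|\le\frac12$ whenever $\|\beta\|<\delta$.

Define a Beltrami coefficient $b_n(\beta)$ on $Gr(\mu_n)$ by
$$b_n=\kappa^*\beta_n\quad\text{on plaques},\qquad b_n=\frac{L'(x)-1}{L'(x)+1}\,\frac{d\bar z}{dz}\quad\text{on strips}.$$
It depends holomorphically on $\beta$ and has norm at most $\frac12$.

For real $\beta$, take the maps $B_P$, $B_A$ and $J$ of (3.6) belonging to $Gr_{\mu_n}(h_{\beta_n})$. The maps $B_P\circ W\circ\kappa$ on plaques and $B_A\circ\exp(L(x)+iy)$ on strips fit together to an equivariant local homeomorphism with coefficient $b_n(\beta)$. It defines a projective structure with the same holonomy as $Gr_{\mu_n}(h_{\beta_n})$. The two structures vary continuously and agree at $\beta=0$. Since the holonomy map is locally injective, they agree throughout the real ball.

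Let $\Theta_n(\beta)$ be the image of $b_n(\beta)$ in the Bers embedding of $T$. The maps $\Theta_n$ are holomorphic on $\{\|\beta\|<\delta\}$, and uniformly bounded by Nehari's theorem. For real $\beta$, the point $\Theta_n(\beta)$ represents $gr_{\mu_n}(h_{\beta_n})\circ q_{\mu_n}^{-1}$. By Proposition 2.3, these differentials converge pointwise to the one representing $gr_\mu(h_\beta)\circ q_\mu^{-1}$.

Apply Vitali's theorem on the complexifications of finite-dimensional real subspaces. It shows that $\Theta_n(\beta)$ converges pointwise for all $\|\beta\|<\delta$. The limit is bounded, and it is holomorphic in $\beta$ after each point evaluation. It is therefore holomorphic as a map of Banach spaces, and $gr_\mu$ is real analytic. ∎

### Proof of (4)

We first show that $gr_\mu^{-1}$ is Lipschitz on bounded sets. Let $k^0$ and $k^1$ lie in a bounded set, at Teichmüller distance $s$. Approximate $\mu$ and $k^0$ as in Lemma 2.1. Then apply that lemma to $k^1\circ(k^0)^{-1}$ and the groups $k_n^0\Gamma_n(k_n^0)^{-1}$, whose injectivity radii at $0$ also tend to infinity. This gives $k_n^1\to k^1$ boundedly, with $k_n^1$ within distance $s$ of $k_n^0$ in $T(\Gamma_n)$.

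Theorem 3.4(a) gives a uniform bound $M$ along the Teichmüller segments joining these points. By the last assertion of Theorem 3.5, their preimages under $gr_{\mu_n}$ have length at most $Cs$. By the proof of (1) and by (2), the endpoints of the preimages converge boundedly to $gr_\mu^{-1}(k^0)$ and $gr_\mu^{-1}(k^1)$. Dilatation is lower semicontinuous, so these two points are within distance $Cs$.

It follows that $d\,gr_\mu$ is bounded below. To see that it is onto, take charts centered at a point and at its image. Given a vector $y$, put $x_t=gr_\mu^{-1}(ty)$. Then $x_t=O(t)$, so $d\,gr_\mu(x_t/t)\to y$. The range is thus dense as well as closed. By the inverse function theorem, $gr_\mu^{-1}$ is real analytic.

For (ii), we describe both topologies by bounded convergence. A sequence $\mu_n$ converges to $\mu$ in $\mathcal{ML}_b$ exactly when it is bounded and the following condition holds: for any Möbius maps $A_n$, the sequences $A_n^*\mu_n$ and $A_n^*\mu$ have the same limit along every subsequence on which both converge boundedly.

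The same criterion, with the Möbius action on $T$, characterizes the convergence $k_n\to k$ in $T$. It is clearly necessary. Conversely, it implies that the Beltrami coefficient of the Douady–Earle extension of $k_n\circ k^{-1}$ tends to $0$ along every sequence of points, and hence uniformly.

The map $\mu\mapsto q_\mu$ is an equivariant bijection, continuous under bounded convergence. It preserves boundedness in both directions, by Proposition 2.3 and the proof of (1). It therefore carries one criterion to the other, and is a homeomorphism. This completes the proof of Theorem 3.2. ∎
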